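\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{assums}[theo]{Assumptions}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}
\newcommand{\mG}{\mathsf G}
\newcommand{\mV}{\mathsf V}
\newcommand{\mE}{\mathsf E}
\newcommand{\mv}{\mathsf v}
\newcommand{\mw}{\mathsf w}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\eps}{\varepsilon}
\newcommand{\hG}{\widehat\Gamma}

\title[Pro-$p$ and Profinite Actions of Special Groups]{Approximate Conjugacy of Pro-$p$ and Profinite Actions of Special Groups}
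\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compare the translation actions of a group on its pro-$p$ and on its profinite completion. For fundamental groups of compact special cube complexes -- among them all right-angled Artin groups and all closed orientable surface groups -- we show that these actions are conjugate up to an error of arbitrarily small measure, for every prime $p$. The proof rests on a permanence theorem for graph products, which we obtain by an elementary surgery on finite actions. We deduce that spectra, rank gradient, and stable integral simplicial volume can be computed from covers of $p$-power degree alone.
\end{abstract}

\maketitle

\section{Introduction}

This paper is devoted to the problem of how much of the finite covering theory of a space is visible in its regular covers of $p$-power degree. Given a finitely generated group $\Gamma$, a finite set $S\subset\Gamma$, and a homomorphism $\rho$ from $\Gamma$ to a finite group $K$, we are going to consider the equations
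\begin{equation}\label{eq:main}
c(sx)=\rho(s)c(x),\qquad s\in S,\ x\in X,
\end{equation}
whose unknowns are a finite set $X$, on which $\Gamma$ has to act through a $p$-group, and a map $c:X\to K$. If $S$ generates $\Gamma$, there is no solution unless $\rho(\Gamma)$ is a $p$-group. We ask instead whether all but an arbitrarily small proportion of these equations can be satisfied. This is possible for all $\rho$ and $S$ precisely when the actions of $\Gamma$ on its pro-$p$ completion $\hG_p$ and on its profinite completion $\hG$ are \emph{weakly equivalent} in the sense of Kechris~\cite{Kec10}.

The action on $\hG$ has been studied extensively. For free groups it weakly contains every probability measure preserving action~\cite{Bow03,Kec12} and is even metrically generic~\cite{BerHenIba22}. The closely related property MD holds for surface groups and virtually fibered hyperbolic $3$-manifold groups~\cite{BowTuc13}; see~\cite{FouWil26} for further examples and~\cite{LubSha04} for its unitary counterpart, property FD. These results draw on arbitrary finite quotients. The comparison with $\hG_p$ goes back to Ab\'ert and Elek~\cite{AbeEle12}. They proved that the pro-$p$ and the prosolvable completion of a finitely generated free group yield weakly equivalent actions, and asked whether the same is true of the profinite completion. Their argument passes through free solvable groups, which are both amenable and residually $p$. It therefore does not reach non-solvable groups $K$, and it makes use of the absence of relations in $\Gamma$. Already for the fundamental group of a closed hyperbolic surface we are not aware of any earlier result of this kind.

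In this paper we solve the comparison problem for all fundamental groups of compact special cube complexes in the sense of Haglund and Wise~\cite{HagWis08}. The groups in the question of Ab\'ert and Elek correspond to complexes of dimension one; our concern is with arbitrary dimension, where the class contains all right-angled Artin groups and, up to finite index, all cubulated hyperbolic groups~\cite{Ago13}. The conclusion is stronger than weak equivalence. By our main Theorem~\ref{thm:special}, for all $p$, $S$, and $\eps>0$ there is an isomorphism of probability spaces $\Phi:\hG_p\to\hG$ such that
\[
\mu\{x\in\hG_p:\Phi(sx)\ne s\Phi(x)\}\le\eps\qquad\text{for all }s\in S.
\]

The decisive step is Theorem~\ref{thm:graph}: approximate solvability of~\eqref{eq:main} is inherited by arbitrary graph products. We enlarge $X$ by one auxiliary variable at a time. Each new variable is driven by a single vertex group, and only over a subset of $X$; it repairs a fixed proportion of the equations that are still untreated, without affecting any other. The relations of $\Gamma$ force that subset to be exactly invariant under all neighboring vertex groups. We secure this by carrying along a coset condition on $c$ which, unlike~\eqref{eq:main}, is never allowed to fail. These results are presented in Section~\ref{sec:main}, along with an exponential error bound that is optimal up to the value of the base.

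In Section~\ref{sec:asymptotic} we turn to the tower of iterated mod $p$ homology covers. We show that it recovers the spectra of all finite covers, the absolute rank gradient, and the stable integral simplicial volume; in particular, the corresponding limits do not depend on $p$.

In Section~\ref{sec:examples} we discuss right-angled groups, surfaces, mapping tori, and hyperbolic manifolds. We find, for instance, that the action of a closed orientable surface group on any of its pro-$p$ completions weakly contains all its probability measure preserving actions, and that the representations of its finite $p$-quotients separate the points of its full group $C^*$-algebra.

\section{General setting}\label{sec:setting}

We first fix the data that enter~\eqref{eq:main}.

\begin{assums}\label{ass:basic}
$p$ is a prime, $\Gamma$ is a countable group, and $\rho:\Gamma\to K$ denotes a homomorphism to a finite group.
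\end{assums}

A \emph{$\Gamma$-space} is a standard probability space with a measure preserving action of $\Gamma$. All these measures will be denoted by $\mu$; finite sets carry the normalized counting measure and compact groups the Haar measure. A \emph{$p$-set} of $\Gamma$ is a nonempty finite set on which $\Gamma$ acts through a $p$-group. Orbits and finite products of $p$-sets are $p$-sets. More generally, let $X$ be a $p$-set, let $P$ be a $p$-group of permutations of a nonempty finite set $Z$, and let $\Gamma$ act on $X\times Z$ in such a way that
\begin{equation}\label{eq:wreath}
g(x,z)=(gx,\beta(g,x)z)\qquad\text{with }\beta(g,x)\in P
\end{equation}
for all $g$ in a generating set. Then $X\times Z$ is a $p$-set, since a permutational wreath product of two finite $p$-groups is a $p$-group.

A \emph{gauge} for $\rho$ on a $\Gamma$-space $X$ is a measurable map $c:X\to K$. For $g\in\Gamma$ we write
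\[
\tau_c(g,x):=c(gx)c(x)^{-1},\qquad \Def_c(g):=\{x\in X:\tau_c(g,x)\neq\rho(g)\},
\]
and call $\delta_c(g):=\mu(\Def_c(g))$ the \emph{defect} of $c$ at $g$. By invariance of $\mu$,
\begin{equation}\label{eq:subadd}
\delta_c(gh)\le\delta_c(g)+\delta_c(h)\quad\text{and}\quad\delta_c(g^{-1})=\delta_c(g),\qquad g,h\in\Gamma.
\end{equation}

\begin{defi}
The group $\Gamma$ is \emph{$p$-flexible} if for every $\rho$ as in Assumptions~\ref{ass:basic}, every finite $S\subset\Gamma$, and every $\eps>0$ there is a gauge $c$ on some $p$-set such that $\delta_c(s)\le\eps$ for all $s\in S$.
\end{defi}

If $\rho(g)\ne1$ and $g$ acts trivially on $X$, then $\delta_c(g)=1$. Hence a residually finite, $p$-flexible group is residually $p$.

Recall that a $\Gamma$-space $Y$ is \emph{weakly contained} in a $\Gamma$-space $X$ if for each finite measurable partition $(A_i)$ of $Y$, each finite $S\subset\Gamma$, and each $\eps>0$ there is a measurable partition $(B_i)$ of $X$ with
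\[
|\mu(sA_i\cap A_j)-\mu(sB_i\cap B_j)|\le\eps\qquad\text{for all }i,j\text{ and all }s\in S.
\]
Weak equivalence means weak containment in both directions. We say that $X$ and $Y$ are \emph{$(S,\eps)$-conjugate} if there is an isomorphism of probability spaces $\Phi:X\to Y$ such that $\mu\{x:\Phi(sx)\neq s\Phi(x)\}\le\eps$ for all $s\in S$. This relation is symmetric, and the errors add up under composition. If it holds for all finite $S$ and all $\eps>0$, then $X$ and $Y$ are \emph{approximately conjugate}; taking $B_i=\Phi^{-1}(A_i)$ shows that they are then weakly equivalent. Completions of $\Gamma$ are always regarded as $\Gamma$-spaces by left translation.

\begin{lemma}\label{lem:equiv}
For finitely generated $\Gamma$ the following are equivalent.
\begin{enumerate}[(a)]
\item $\Gamma$ is $p$-flexible.
\item For all $\rho$, all finite $S\subset\Gamma$, and all $\eps>0$ there is a gauge $c$ on $\hG_p$ with $\delta_c(s)\le\eps$ for all $s\in S$.
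\item $\hG_p$ and $\hG$ are weakly equivalent.
\end{enumerate}
\end{lemma}

\begin{proof}
Given a gauge on a $p$-set, there is an orbit $O$ such that restriction to $O$ does not increase $\sum_{s\in S}\delta_c(s)$. Composing with an orbit map $\hG_p\to O$, which is equivariant and measure preserving, we see that (a) implies (b). Conversely, a gauge on $\hG_p$ factors through a finite quotient of $\hG_p$ after a modification on a set of arbitrarily small measure. Hence (b) implies (a).

Let (b) hold. As $\hG_p$ is a factor of $\hG$, we only have to show that $\hG$ is weakly contained in $\hG_p$. By approximation, it suffices to treat the partition $(A_k)_{k\in K}$ of $\hG$ into the fibers of the extension of an epimorphism $\rho:\Gamma\to K$. Enlarge $S$ so that $\rho(S)=K$, take $c$ as in (b), and let $B_k:=c^{-1}(k)$. Then $\mu(sB_k\triangle B_{\rho(s)k})\le\eps$ for $s\in S$. It follows that $|\mu(B_k)-|K|^{-1}|\le\eps$, and then that $\mu(sB_k\cap B_l)$ differs from $\mu(sA_k\cap A_l)$ by at most $2\eps$.

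Finally, let (c) hold. We may assume $\rho$ to be onto. If $(B_k)$ approximates the above partition $(A_k)$ up to $\eps$, then the gauge that equals $k$ on $B_k$ has defect $1-\sum_k\mu(sB_k\cap B_{\rho(s)k})\le|K|\eps$ at each $s\in S$.
\end{proof}

Our second set of assumptions is combinatorial.

\begin{assums}\label{ass:graph}
$\mG=(\mV,\mE)$ is a finite simple graph, $(\Gamma_\mv)_{\mv\in\mV}$ is a family of countable groups, and $\Gamma$ is their \emph{graph product}, i.e., the quotient of their free product by the relations
\[
gh=hg,\qquad g\in\Gamma_\mv,\ h\in\Gamma_\mw,\ \{\mv,\mw\}\in\mE.
\]
\end{assums}

We write $\mv\sim\mw$ for adjacent vertices and denote by $\Lambda_\mv$ the subgroup generated by all $\Gamma_\mw$ with $\mw\sim\mv$. If every $\Gamma_\mv$ is infinite cyclic, $\Gamma$ is a \emph{right-angled Artin group}.

A subgroup $H$ of a group is a \emph{virtual retract} if there are a subgroup $H_0\supset H$ of finite index and a homomorphism $H_0\to H$ that restricts to the identity on $H$. By a \emph{compact special group} we mean the fundamental group of a compact, connected, nonpositively curved cube complex which is special ($A$-special, in the terminology of~\cite{HagWis08}). Only the following two facts about these groups will be needed.
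\begin{enumerate}[(S1)]
\item Every compact special group is isomorphic to a virtual retract of a right-angled Artin group~\cite[Thm.~4.2 and \S6]{HagWis08}.
\item Right-angled Artin groups are residually torsion-free nilpotent~\cite{DucKro92}. Consequently, each of their nontrivial finitely generated subgroups maps onto $\Z$.
\end{enumerate}

\section{Approximate conjugacy of pro-$p$ and profinite actions}\label{sec:main}

We begin with two permanence properties, which will reduce our main result to a statement about graph products.

\begin{lemma}\label{lem:retract}
A virtual retract $H$ of a $p$-flexible group $\Gamma$ is $p$-flexible.
\end{lemma}

\begin{proof}
Let $r:H_0\to H$ be a retraction defined on a subgroup of finite index, and let $\rho:H\to K$ be given. The intersection $N$ of all $\Gamma$-conjugates of $\Ker(\rho\circ r)$ has finite index. Set $Q:=\Gamma/N$ and $Q_0:=H_0/N$, and let $\bar\rho:Q_0\to K$ be induced by $\rho\circ r$. Choose representatives $t$ of the cosets $Q_0t$ and define $\pi:Q\to K$ by $\pi(q_0t):=\bar\rho(q_0)$. Then
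\[
\pi(hq)=\rho(h)\pi(q),\qquad h\in H,\ q\in Q.
\]
If $c$ is a gauge for $\Gamma\to Q$ on a $p$-set $X$, then $X$ is also a $p$-set of $H$, and $\pi\circ c$ is a gauge for $\rho$ with $\delta_{\pi\circ c}(h)\le\delta_c(h)$ for all $h\in H$.
\end{proof}

The next result is a pro-$p$ analog of~\cite[Thm.~1.4]{BowTuc13}, and formula~\eqref{eq:induced} below is modeled on the proof given there. In place of the Rokhlin lemma of Ornstein and Weiss~\cite{OrnWei80} we use the familiar device of selecting the least element in a random order, cf.~\cite{Bro97}.

\begin{prop}\label{prop:amenable}
Let $N$ be a $p$-flexible normal subgroup of $\Gamma$ such that
\begin{enumerate}[(1)]
\item $\Gamma/N$ is amenable and residually $p$, and
\item each normal subgroup of $p$-power index in $N$ contains $N\cap H$ for some normal subgroup $H$ of $p$-power index in $\Gamma$.
\end{enumerate}
Then $\Gamma$ is $p$-flexible. In particular, amenable residually $p$ groups are $p$-flexible, and so are all groups with a $p$-flexible normal subgroup of $p$-power index.
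\end{prop}

\begin{proof}
Fix $\rho$, $S$, and $\eps$, and write $\bar s$ for the image of $s$ in $\Gamma/N$. By (1) there are a nonempty finite set $F\subset\Gamma/N$ with $|F\triangle\bar s^{-1}F|\le\eps|F|$ for all $s\in S$ and a finite $p$-quotient $P_0$ of $\Gamma/N$ into which each $F\cup\bar s^{-1}F$ injects. Let $X_0$ be the set of pairs $(y,<)$, where $y\in P_0$ and $<$ is a linear order on $P_0$, with $\Gamma$ acting on $y$ only. Let $J(y,<)$ be the element $f\in F$ for which $f^{-1}y$ is least. Given $y$ and $s$, for a proportion at least $1-\eps$ of all orders the element $f\in F\cup\bar s^{-1}F$ that minimizes $f^{-1}y$ lies in $F\cap\bar s^{-1}F$. In that case
\begin{equation}\label{eq:J}
J(y,<)=f\quad\text{and}\quad J(sy,<)=\bar sf.
\end{equation}

Choose lifts $t_f\in\Gamma$ of the elements $f\in F$. The products $t_{\bar sf}^{-1}st_f$ with $s\in S$ and $f\in F\cap\bar s^{-1}F$ form a finite set $S'\subset N$. Take a gauge $e$ for $\rho|_N$ on a $p$-set $Z$ of $N$ with defects at most $\eps$ on $S'$. By (2) there is a finite $p$-quotient $P_1=\Gamma/H$ such that $N\cap H$ acts trivially on $Z$. Let $\Gamma$ act on $X_1:=P_1\times Z$ through the first factor. Fix representatives $r$ of the right cosets of the image of $N$ in $P_1$ and set $c_1(nr,z):=e(nz)$ for $n\in N$. This is well defined, and $\delta_{c_1}(h)=\delta_e(h)$ for all $h\in N$.

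On the $p$-set $X_0\times X_1$ we now consider
\begin{equation}\label{eq:induced}
c(x_0,x_1):=\rho(t_f)\,c_1(t_f^{-1}x_1),\qquad f:=J(x_0).
\end{equation}
If $x_0$ satisfies~\eqref{eq:J} and $h:=t_{\bar sf}^{-1}st_f$, then $c(sx_0,sx_1)=\rho(t_{\bar sf})c_1(ht_f^{-1}x_1)$. This equals $\rho(s)c(x_0,x_1)$ unless $t_f^{-1}x_1\in\Def_{c_1}(h)$. Hence $\delta_c(s)\le2\eps$.

The first special case is $N=\{1\}$. In the second one, (2) holds because the finitely many $\Gamma$-conjugates of a normal subgroup of $p$-power index in $N$ intersect in a subgroup of $p$-power index.
\end{proof}

Let now Assumptions~\ref{ass:graph} hold. Given $\rho:\Gamma\to K$, we set $K_\mv:=\rho(\Gamma_\mv)$ and denote by $C_\mv$ the centralizer of $K_\mv$ in $K$, so that $K_\mw\subset C_\mv$ whenever $\mw\sim\mv$. We call a gauge $c$ on a $p$-set $X$ \emph{admissible} if
\begin{equation}\label{eq:adm}
\tau_c(g,x)\in K_\mv\qquad\text{for all }\mv\in\mV,\ g\in\Gamma_\mv,\ x\in X.
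\end{equation}
This asks for less than~\eqref{eq:main}, but at every point. Its purpose is the identity
\begin{equation}\label{eq:coset}
C_\mv\,c(hx)=C_\mv\,c(x),\qquad h\in\Lambda_\mv,\ x\in X,
\end{equation}
which follows by applying~\eqref{eq:adm} to the neighbors of $\mv$. The following surgery is the core of the paper.

\begin{lemma}\label{lem:surgery}
Let $c$ be an admissible gauge on a $p$-set $X$ of $\Gamma$, let $\mv\in\mV$, and let $U\subset X$ be a $\Lambda_\mv$-invariant set of fixed points of $\Gamma_\mv$. Let $Z$ be a $p$-set of $\Gamma_\mv$ and $e:Z\to K_\mv$ a gauge for $\rho|_{\Gamma_\mv}$. Then $X':=X\times Z$ can be turned into a $p$-set of $\Gamma$ with an admissible gauge $c'$ and a $\Lambda_\mv$-invariant set $U'$ of fixed points of $\Gamma_\mv$ such that the following hold.
\begin{enumerate}[(1)]
\item If $g\in\Gamma_\mw$ and $\mw\neq\mv$, then $g(x,z)=(gx,z)$ and $\delta_{c'}(g)=\delta_c(g)$.
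\item $\mu(U')\le(1-|K|^{-1})\,\mu(U)$.
\item If $g\in\Gamma_\mv$, then
\[
\mu(\Def_{c'}(g)\setminus U')=\mu(\Def_c(g)\setminus U)+\bigl(\mu(U)-\mu(U')\bigr)\delta_e(g).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $k\in K$ such that
\[
B:=\{x\in U:c(x)\in C_\mv k\}
\]
satisfies $\mu(B)\ge\mu(U)/|K|$. By~\eqref{eq:coset}, $B$ is $\Lambda_\mv$-invariant. For $\mw\ne\mv$ we let $\Gamma_\mw$ act on $X'$ as prescribed in (1), and for $g\in\Gamma_\mv$ we set
\[
g(x,z):=\begin{cases}(x,gz)&\text{if }x\in B,\\ (gx,z)&\text{if }x\notin B.\end{cases}
\]
This is an action of $\Gamma_\mv$, since $B$ consists of fixed points and $X\setminus B$ is therefore $\Gamma_\mv$-invariant.

Let us check the relations of the graph product. Those that do not involve $\Gamma_\mv$ are inherited from $X$. Let $g\in\Gamma_\mv$ and $h\in\Gamma_\mw$ with $\mw\sim\mv$. Because $h$ preserves $B$, both $gh$ and $hg$ send $(x,z)$ to $(hx,gz)$ if $x\in B$, and to $(ghx,z)$ otherwise. We have thus defined an action of $\Gamma$. It is of the form~\eqref{eq:wreath}, hence $X'$ is a $p$-set. The set $U':=(U\setminus B)\times Z$ is $\Lambda_\mv$-invariant, is fixed pointwise by $\Gamma_\mv$, and satisfies (2).

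The new gauge is
\begin{equation}\label{eq:newgauge}
c'(x,z):=c(x)\,k^{-1}e(z)k.
\end{equation}
Whenever $g(x,z)=(gx,z)$, the factor on the right cancels and we obtain
\begin{equation}\label{eq:old}
\tau_{c'}(g,(x,z))=\tau_c(g,x).
\end{equation}
Among the elements of the vertex groups, this only leaves out the case $g\in\Gamma_\mv$, $x\in B$. In that case $c(x)k^{-1}\in C_\mv$ commutes with all values of $e$, so that $c'(x,z)=e(z)c(x)$ for all $z\in Z$ and
\begin{equation}\label{eq:new}
\tau_{c'}(g,(x,z))=e(gz)e(z)^{-1}=\tau_e(g,z)\in K_\mv.
\end{equation}
By~\eqref{eq:old} and~\eqref{eq:new}, $c'$ is admissible and (1) holds. Moreover, for $g\in\Gamma_\mv$ the set $\Def_{c'}(g)\setminus U'$ is the disjoint union of $(\Def_c(g)\setminus U)\times Z$ and $B\times\Def_e(g)$. As $\mu(B)=\mu(U)-\mu(U')$, this is (3).
\end{proof}

\begin{theo}\label{thm:graph}
Under Assumptions~\ref{ass:graph}, $\Gamma$ is $p$-flexible if and only if every $\Gamma_\mv$ is $p$-flexible.
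\end{theo}

\begin{proof}
Each $\Gamma_\mv$ is a retract of $\Gamma$, so the condition is necessary by Lemma~\ref{lem:retract}.

Conversely, fix $\rho:\Gamma\to K$, finite sets $S_\mv\subset\Gamma_\mv$, and $\eta>0$. In view of~\eqref{eq:subadd}, it is enough to find a gauge on a $p$-set whose defects on $\bigcup_\mv S_\mv$ are at most $2\eta$. We start with the one-point set and the constant gauge $1$, which is admissible, and treat the vertices one after another. We maintain an admissible gauge on a $p$-set such that
\begin{itemize}
\item the defects on $S_\mw$ are at most $2\eta$ if $\mw$ has been treated, and
\item $\Gamma_\mw$ acts trivially if $\mw$ has not been treated.
\end{itemize}

Let $(X_0,c_0)$ be the current pair and $\mv$ an untreated vertex. Since $\Gamma_\mv$ is $p$-flexible, there is a gauge $e:Z\to K_\mv$ on a $p$-set of $\Gamma_\mv$ with defects at most $\eta$ on $S_\mv$. As $\Gamma_\mv$ acts trivially on $X_0$, we can apply Lemma~\ref{lem:surgery} with $U_0:=X_0$. Iterating it, always with the same $Z$ and $e$, we obtain triples $(X_n,c_n,U_n)$. By part (1) of the lemma, the two properties above persist for all $\mw\neq\mv$. By (2) and (3),
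\[
\mu(U_n)\le(1-|K|^{-1})^n\quad\text{and}\quad\mu(\Def_{c_n}(g)\setminus U_n)=(1-\mu(U_n))\,\delta_e(g),\qquad g\in\Gamma_\mv.
\]
Hence $\delta_{c_n}(s)\le\eta+(1-|K|^{-1})^n\le2\eta$ for all $s\in S_\mv$ once $n$ is large. This completes the treatment of $\mv$, and the assertion follows after $|\mV|$ such rounds.
\end{proof}

We next upgrade $p$-flexibility to approximate conjugacy. By an \emph{intermediate completion} we mean a quotient $Y$ of $\hG$ by a closed normal subgroup contained in the kernel of $\hG\to\hG_p$. The pronilpotent, the prosolvable, and the profinite completion are examples.

\begin{theo}\label{thm:conj}
Let $\Gamma$ be finitely generated and $p$-flexible, and let it admit an epimorphism $\varphi:\Gamma\to\Z$. Let $Y$ be an intermediate completion and $T$ a standard probability space, possibly a single point, with the trivial action. Then $Y\times T$ and $\hG_p$ are approximately conjugate.
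\end{theo}

\begin{proof}
Write $X:=\hG_p$, let $N$ be the kernel of the canonical map $\pi:Y\to X$, and fix $S$ and $\eps$. We call a map $a$ on $X$ \emph{equivariant at $(s,x)$} if $a(sx)=sa(x)$.

\emph{Step 1: an almost equivariant section of $\pi$.} We shall use the following correction. Let $q:A\to B$ be an epimorphism between quotients of $\hG$ that is compatible with the maps from $\Gamma$, and let $j:B\to A$ be a continuous section~\cite[Prop.~2.2.2]{RibZal10}. For Borel maps $a:X\to A$ and $b:X\to B$ define
\begin{equation}\label{eq:correct}
a'(x):=a(x)\,j\bigl(q(a(x))^{-1}b(x)\bigr).
\end{equation}
Then $q\circ a'=b$. If $a$ and $b$ are equivariant at $(s,x)$, then the argument of $j$ takes the same value at $x$ and at $sx$, so $a'$ is equivariant at $(s,x)$, too.

Since $\Gamma$ is finitely generated, $Y$ is the inverse limit of a sequence of finite quotients $Q_1\leftarrow Q_2\leftarrow\cdots$. Lemma~\ref{lem:equiv} yields gauges $c_n:X\to Q_n$ with defects at most $2^{-n}\eps$ on $S$. Let $c_1':=c_1$, and let $c'_{n+1}$ be obtained from $a=c_{n+1}$ and $b=c'_n$ by~\eqref{eq:correct}. The maps $c'_n$ are compatible and define a Borel map $X\to Y$, which is equivariant wherever all $c_n$ are. Correcting this map once more, with $q=\pi$ and $b=\mathrm{id}_X$, we arrive at a Borel map $\sigma:X\to Y$ with
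\[
\pi\circ\sigma=\mathrm{id}_X\quad\text{and}\quad\mu\{x:\sigma(sx)\ne s\sigma(x)\}\le\eps,\qquad s\in S.
\]
By Weil's integration formula, the Borel bijection $X\times N\ni(x,n)\mapsto\sigma(x)n\in Y$ is measure preserving. Therefore $Y\times T$ is $(S,\eps)$-conjugate to $X\times T'$, where $\Gamma$ acts trivially on $T':=N\times T$.

\emph{Step 2: absorbing the trivial factor.} Extend $\varphi$ to $\varphi:X\to\Z_p$ and pick $t\in\Gamma$ with $\varphi(t)=1$. Choose $m$ such that $|\varphi(s)|\le\eps p^m$ for all $s\in S$, and let $L$ be the closed subgroup of $X$ generated by $t^{p^m}$. Being a procyclic pro-$p$ group, $L$ is mapped isomorphically onto $p^m\Z_p$ by $\varphi$. Hence each coset $xL$ contains exactly one point $d(xL)$ of the compact set
\[
D:=\varphi^{-1}(\{0,1,\dots,p^m-1\}),
\]
and $(xL,l)\mapsto d(xL)l$ is an isomorphism of probability spaces from $X/L\times L$ onto $X$. We have $d(sxL)=sd(xL)$ as soon as $0\le\varphi(s)+\varphi(d(xL))<p^m$. Since $\varphi(d(xL))$ is uniformly distributed on $\{0,\dots,p^m-1\}$, this fails with probability at most $\eps$.

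Thus $X$ is $(S,\eps)$-conjugate to $X/L\times L$, with $\Gamma$ acting on the first factor only, and accordingly $X\times T'$ is $(S,\eps)$-conjugate to $X/L\times(L\times T')$. But $L$ and $L\times T'$ are atomless standard probability spaces, hence isomorphic. Altogether, $Y\times T$ and $X$ are $(S,3\eps)$-conjugate.
\end{proof}

All ingredients of our main result are now available.

\begin{theo}\label{thm:special}
Let $\Gamma$ be a compact special group or, more generally, a virtual retract of a right-angled Artin group. Then $\Gamma$ is $p$-flexible for every prime $p$. Its actions on the profinite, the prosolvable, the pronilpotent, and all pro-$p$ completions are pairwise approximately conjugate, and in particular weakly equivalent.
\end{theo}

\begin{proof}
The group $\Z$ is $p$-flexible by Proposition~\ref{prop:amenable}. So are right-angled Artin groups by Theorem~\ref{thm:graph}, and so is $\Gamma$ by (S1) and Lemma~\ref{lem:retract}. As a virtual retract of a finitely generated group, $\Gamma$ is finitely generated. If it is trivial, there is nothing more to prove. Otherwise it maps onto $\Z$ by (S2), and Theorem~\ref{thm:conj} applies for every $p$.
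\end{proof}

\begin{rem}\label{rem:limits}
(1) For nontrivial $\Gamma$ the error cannot be removed. If $q\ne p$ is a prime, the transitive action of $\Gamma$ on $\Z/q\Z$ induced by $\varphi$ is a factor of $\hG$, but not of $\hG_p$.

(2) Being residually $p$ does not imply $p$-flexibility. For a gauge $c$ on a $p$-set $X$, let $\xi\in\ell^2(X\times K)$ be the normalized indicator function of its graph, so that $\|g\xi-\xi\|^2=2\delta_c(g)$. If $\Gamma$ has property (T) and the defects on a finite Kazhdan set are small enough, then $\xi$ is close to an invariant vector and $\delta_c(g)<1$ for \emph{all} $g\in\Gamma$. The kernel of the action on $X$ is then contained in $\Ker\rho$. Hence all finite quotients of a $p$-flexible Kazhdan group are $p$-groups. This rules out the principal congruence subgroup of level $p$ in $\mathrm{SL}_3(\Z)$, which is residually $p$.
\end{rem}

For infinite cyclic vertex groups the surgery can be carried out in steps of degree $p$. Geometrically, each step is a cyclic cover dual to a family of disjoint hyperplanes, much as in Agol's towers~\cite{Ago08}. This leads to a quantitative statement.

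\begin{prop}\label{prop:rate}
Let $\Gamma$ be as in Theorem~\ref{thm:special}, let $S$ be a finite generating set, and let $\rho:\Gamma\to K$ be given. There are $C>0$ and $\theta\in(0,1)$ such that for all primes $p$ and all $n\ge0$ some $p$-set with $p^n$ points carries a gauge with
\[
\max_{s\in S}\delta_c(s)\le C\theta^n.
\]
Unless $\rho(\Gamma)$ is a $p$-group, every gauge on a $p$-set with $p^n$ points satisfies $\max_{s\in S}\delta_c(s)\ge p^{-n}$.
\end{prop}

\begin{proof}
If all defects on $S$ vanish, then by~\eqref{eq:subadd} all defects do, and $\rho$ factors through the $p$-group acting on the $p$-set. This proves the lower bound.

By~\eqref{eq:subadd} and the proof of Lemma~\ref{lem:retract}, which does not change the underlying set, it suffices to prove the upper bound for a nontrivial right-angled Artin group with its standard generators $a_\mv$. We construct inductively admissible gauges with the additional property
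\begin{equation}\label{eq:parallel}
\tau_c(a_\mv,a_\mw x)=\tau_c(a_\mv,x)\qquad\text{for all }\mv\sim\mw,\ x\in X,
\end{equation}
starting from the one-point set. Let $\Delta:=\sum_\mv\delta_c(a_\mv)$. If $\Delta=0$, we pass to $p$ disjoint copies of $X$. Otherwise there are $\mv\in\mV$, $k\in K$, and $t\in K_\mv\setminus\{\rho(a_\mv)\}$ such that
\[
B:=\{x\in X:c(x)\in C_\mv k,\ \tau_c(a_\mv,x)=t\}
\]
has measure at least $\Delta/(|\mV||K|^2)$. By~\eqref{eq:coset} and~\eqref{eq:parallel}, $B$ is $\Lambda_\mv$-invariant. Therefore
\[
a_\mv(x,j):=(a_\mv x,j+\mathbf 1_B(x)),\qquad a_\mw(x,j):=(a_\mw x,j)\quad\text{for }\mw\ne\mv
\]
turns $X\times\Z/p\Z$ into a $p$-set. Define $c'$ by~\eqref{eq:newgauge}, with $e(j):=(\rho(a_\mv)t^{-1})^j$ for $0\le j<p$. Then~\eqref{eq:old} holds for all standard generators and all points, except for $a_\mv$ over $B$. For $x\in B$, both $c(x)$ and $c(a_\mv x)=tc(x)$ lie in $C_\mv k$, because $K_\mv$ is abelian. Thus
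\[
\tau_{c'}(a_\mv,(x,j))=e(j+1)\,t\,e(j)^{-1}\in K_\mv,\qquad x\in B,
\]
with $j+1$ taken modulo $p$. This expression does not depend on $x\in B$, and it equals $\rho(a_\mv)$ for $0\le j\le p-2$. Hence $c'$ is admissible and satisfies~\eqref{eq:parallel}, and $\Delta$ has dropped by at least $\frac{p-1}{p}\mu(B)$. The claim follows with $\theta:=1-(2|\mV||K|^2)^{-1}$.
\end{proof}

\section{Asymptotic properties}\label{sec:asymptotic}

Throughout this section $\Gamma$ is finitely generated, infinite, residually finite, and $p$-flexible; by Theorem~\ref{thm:special} and (S2), any nontrivial compact special group will do. We consider the series
\[
\Gamma^{(0)}:=\Gamma,\qquad\Gamma^{(n+1)}:=[\Gamma^{(n)},\Gamma^{(n)}]\,(\Gamma^{(n)})^p,
\]
which corresponds to the tower of iterated mod $p$ homology covers. It is cofinal among the normal subgroups of $p$-power index. As $\Gamma$ is residually $p$, it has trivial intersection, and the actions on $\hG_p$ and $\hG$ are free and ergodic. We denote by $\lambda_n$ the representation of $\Gamma$ on $\ell^2(\Gamma/\Gamma^{(n)})$.

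Let us first look at spectra. The next result applies, e.g., to the combinatorial Laplacians in any degree on the finite covers of a finite complex with fundamental group $\Gamma$.

\begin{prop}\label{prop:spectra}
Let $\pi$ be a finite-dimensional unitary representation of $\Gamma$ with finite image, and let $a$ be a self-adjoint matrix over $\C[\Gamma]$. Then
\[
\spec\pi(a)\subset\overline{\bigcup_{n\ge0}\spec\lambda_n(a)}.
\]
In particular, $\|\pi(b)\|\le\sup_n\|\lambda_n(b)\|$ for all $b\in\C[\Gamma]$.
\end{prop}

\begin{proof}
Let $\mathcal H$ be the space of $\pi$, and take $K:=\pi(\Gamma)$ and $\rho:=\pi$. A gauge $c$ on a $p$-set $X$ defines an isometry
\[
V:\mathcal H\to L^2(X;\mathcal H),\qquad(V\xi)(x):=c(x)^{-1}\xi.
\]
Let $(\lambda(g)f)(x):=f(g^{-1}x)$. The functions $\lambda(g)V\xi$ and $V\pi(g)\xi$ agree outside $\Def_c(g^{-1})$, whence
\[
\|\lambda(g)V-V\pi(g)\|\le2\sqrt{\delta_c(g)}.
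\]
Making the defects small on the finitely many group elements that occur in $a$, and applying $V$ componentwise to an eigenvector, we see that each eigenvalue of $\pi(a)$ is as close as we wish to the spectrum of the self-adjoint operator $\lambda(a)$. Finally, $\lambda$ factors through some $\Gamma/\Gamma^{(n)}$ and is thus contained in a multiple of $\lambda_n$. For the last assertion take $a=b^*b$.
\end{proof}

Recall that $\Gamma$ has \emph{property MD} if every $\Gamma$-space is weakly contained in $\hG\times[0,1]$, with the trivial action on the second factor. This implies property FD, so that the norm of the full group $C^*$-algebra $C^*(\Gamma)$ is the supremum of the norms in representations with finite image, see~\cite{Kec12,BowTuc13}.

\begin{cor}\label{cor:MD}
If $\Gamma$ has property MD and maps onto $\Z$, then every $\Gamma$-space is weakly contained in $\hG_p$, and
\[
\|b\|_{C^*(\Gamma)}=\lim_{n\to\infty}\|\lambda_n(b)\|\qquad\text{for all }b\in\C[\Gamma].
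\]
\end{cor}

\begin{proof}
The first claim is Theorem~\ref{thm:conj} with $Y=\hG$ and $T=[0,1]$, combined with transitivity of weak containment. The second follows from Proposition~\ref{prop:spectra}, since $\lambda_n$ is contained in $\lambda_{n+1}$.
\end{proof}

We conclude with two invariants that are defined as infima over all finite covers. We write $\rk H$ for the least number of generators of a group $H$. For a closed, connected, oriented manifold $M$, we let $\|M\|_\Z$ be the least $\ell^1$-norm of an integral singular fundamental cycle.

\begin{cor}\label{cor:gradients}
\begin{enumerate}[(1)]
\item With $H$ ranging over all subgroups of finite index,
\[
\lim_{n\to\infty}\frac{\rk\Gamma^{(n)}-1}{[\Gamma:\Gamma^{(n)}]}=\inf_H\frac{\rk H-1}{[\Gamma:H]}.
\]
\item Let $\Gamma=\pi_1(M)$ for a closed, connected, oriented manifold $M$, and let $M_n$ be the cover associated with $\Gamma^{(n)}$. With $M'$ ranging over all finite connected covers,
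\[
\lim_{n\to\infty}\frac{\|M_n\|_\Z}{[\Gamma:\Gamma^{(n)}]}=\inf_{M'}\frac{\|M'\|_\Z}{\deg(M'\to M)}.
\]
\end{enumerate}
\end{cor}

\begin{proof}
By Lemma~\ref{lem:equiv}, $\hG_p$ and $\hG$ are weakly equivalent.

(1) For a chain of normal subgroups $H_n$ of finite index with trivial intersection, $(\rk H_n-1)/[\Gamma:H_n]$ converges to the cost of the action on $\varprojlim\Gamma/H_n$, minus one~\cite[Thm.~1]{AbeNik12}. We apply this to $(\Gamma^{(n)})$ and to a chain that is cofinal among all subgroups of finite index. By Schreier's inequality, the limit along the latter is the infimum in (1). It remains to use that weakly equivalent free ergodic actions of an infinite finitely generated group have the same cost~\cite[Cor.~10.14]{Kec10}.

(2) By~\cite[Thm.~2.6]{FriLohPag16}, the two sides are the integral foliated simplicial volumes of $M$ parametrized by $\hG_p$ and by $\hG$, respectively. For free atomless $\Gamma$-spaces this quantity is monotone with respect to weak containment~\cite[Thm.~1.5]{FriLohPag16}.
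\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Right-angled groups and graph braid groups}
Theorem~\ref{thm:special} applies to every right-angled Artin group, with no restriction on the defining graph. It also applies to the braid groups of finite graphs, since their discretized configuration spaces admit local isometries to Salvetti complexes~\cite{CriWie04} and are therefore special.

For graph products of finitely generated, residually finite, amenable groups we obtain a complete answer from Lemma~\ref{lem:equiv}, Proposition~\ref{prop:amenable}, and Theorem~\ref{thm:graph}: the actions on $\hG_p$ and $\hG$ are weakly equivalent if and only if every vertex group is residually $p$. For a nontrivial right-angled Coxeter group this happens exactly when $p=2$.

\subsection{Surface groups}
The fundamental group $\Gamma$ of a closed orientable surface of positive genus is compact special, cf.~\cite{CriWie04}, and has property MD~\cite{BowTuc13}. By Corollary~\ref{cor:MD}, for every prime $p$ the action on $\hG_p$ weakly contains all probability measure preserving actions of $\Gamma$, and the canonical homomorphism
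\[
C^*(\Gamma)\to\prod_{n\ge0}\C[\Gamma/\Gamma^{(n)}]
\]
is injective. By Proposition~\ref{prop:amenable}, the groups of closed non-orientable surfaces are $2$-flexible.

\subsection{Mapping tori}\label{sec:tori}
Let $N$ be a compact special group and let $\alpha$ be an automorphism of $N$ that acts unipotently on $H_1(N;\F_p)=N/N^{(1)}$. We claim that $\Gamma:=N\rtimes_\alpha\Z$ is $p$-flexible. The automorphisms of a finite $p$-group that are trivial on its Frattini quotient form a $p$-group. Hence the order of $\alpha$ on $N/N^{(n)}$ is a power $p^m$ of $p$, and $(N/N^{(n)})\rtimes\Z/p^m\Z$ is a finite $p$-quotient of $\Gamma$ whose kernel meets $N$ in $N^{(n)}$. This verifies condition (2) of Proposition~\ref{prop:amenable}, and condition (1) is clear.

Since $\Gamma$ maps onto $\Z$, Theorem~\ref{thm:conj} applies, whether or not $\Gamma$ is special. If $N$ is a nontrivial free or closed orientable surface group, then $\Gamma$ has property MD by~\cite[Thm.~1.4]{BowTuc13}, and Corollary~\ref{cor:MD} applies as well. For a surface bundle with monodromy in the Torelli group, this is the case for all primes at once.

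\subsection{Hyperbolic manifolds}
By Agol's theorem~\cite{Ago13}, a hyperbolic group that acts properly and cocompactly on a CAT(0) cube complex has a compact special subgroup of finite index. Thus every closed hyperbolic $3$-manifold, and also every closed arithmetic hyperbolic manifold of simplest type~\cite{BerHagWis11}, has a finite oriented cover $M$ whose fundamental group satisfies Theorem~\ref{thm:special}. Passing to a cover cannot be avoided in general, as all pro-$p$ completions of the group of a homology sphere are trivial.

Let $M$ be such a cover in dimension $3$, or else a closed, oriented, fibered hyperbolic $3$-manifold whose monodromy is unipotent mod $p$, as in Section~\ref{sec:tori}. Then $\Gamma=\pi_1(M)$ has property MD by~\cite{Ago13,BowTuc13}, so that $\hG_p$ weakly contains every $\Gamma$-space. Moreover, the infimum in Corollary~\ref{cor:gradients}(2) equals the simplicial volume of $M$ by~\cite[Thm.~1.7]{FriLohPag16}. Denoting by $v_3$ the volume of the regular ideal tetrahedron, we conclude that the iterated mod $p$ homology covers of $M$ satisfy
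\[
\lim_{n\to\infty}\frac{\|M_n\|_\Z}{\vol(M_n)}=\frac1{v_3}.
\]

\end{document}
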